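\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\sL}{\mathsf L}
\newcommand{\HS}{\mathrm{HS}}

\title{The Baker--Gammel--Wills conjecture for rapidly approximable functions and non-Hermitian orthogonal polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Baker, Gammel and Wills conjectured that a function meromorphic in the unit disk is, away from its poles, the locally uniform limit of a subsequence of its diagonal Pad\'e approximants. This is false in general. We prove it whenever the errors $\rho_n$ of best rational approximation satisfy $\rho_n^{1/n}=O((\log n)^{-\gamma})$ for some $\gamma>2$, a condition that allows essential singularities and natural boundaries. We also prove it in the whole plane for every meromorphic function of lower hyper-order less than one. For holomorphic functions we identify the subsequence: one may take the indices that maximize $|H_n|e^{Sn^2}$ as $S\to\infty$, where $H_n$ is the Hankel determinant of the Taylor coefficients. The Pad\'e denominators are non-Hermitian orthogonal polynomials, and the proof is a bound on their Riemann--Hilbert problem after normalization with a $g$-function. We obtain the $g$-function from a convex variational problem, and the contour from a maximum principle.
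\end{abstract}

\tableofcontents

\section{Introduction}

Let $f(z)=\sum_{k\ge0}c_kz^k$ be holomorphic at the origin. Its $n$th diagonal Pad\'e approximant is the rational function $[n/n]=P/Q$ determined by
\[
\deg P\le n,\qquad \deg Q\le n,\qquad Q\not\equiv0,\qquad Qf-P=O(z^{2n+1}).
\]
These approximants can have \emph{spurious poles}, unrelated to any singularity of $f$. Wallin \cite{Wal} found an entire function for which the sequence $[n/n](z)$ is unbounded at every $z\neq0$. In 1961 Baker, Gammel and Wills \cite{BGW} conjectured that a subsequence always escapes this problem. In the form stated in \cite{L03}, the conjecture says that if $f$ is meromorphic in the unit disk, then a subsequence of $[n/n]$ converges to $f$ uniformly on compact subsets of the disk that contain no pole of $f$.

Lubinsky \cite{L03} disproved this with a Rogers--Ramanujan continued fraction, and Buslaev \cite{Bus} gave a holomorphic counterexample, which is algebraic. The question is then for which functions the conjecture holds, and in particular whether it holds for functions meromorphic in the plane; see \cite{Sta,L14}.

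Weaker forms of convergence are known for large classes. The Nuttall--Pommerenke theorem \cite{Nut,Pom} gives convergence in capacity when the singular set has capacity zero. Gonchar \cite{Gon} proved convergence in measure when the errors of best rational approximation satisfy $\rho_n^{1/n}\to0$. Edrei \cite{Edr} proved convergence almost everywhere for functions with finitely many essential singularities of total order less than two. The published results on \emph{uniform} convergence that we know of require more structure. Besides Markov functions, they concern P\'olya frequency series \cite{AE}, hyperelliptic functions in general position \cite{Sue}, entire functions whose coefficients decay very fast or irregularly \cite{L85a,L85b}, and generic entire functions \cite{L85a,L19}. For rows of the Pad\'e table of an entire function, a convergent subsequence always exists \cite{BGS}.

We prove the conjecture for Gonchar's class, with a logarithmic rate imposed on $\rho_n^{1/n}$. We also prove it for functions meromorphic in the plane whose Nevanlinna characteristic is at most $\exp(R^\eta)$, $\eta<1$, along some sequence $R\to\infty$. No regularity, positivity or genericity is assumed. We do not settle the conjecture for entire functions of arbitrary growth; see Remark \ref{rem:limit}.

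Our problem is related to the work of Charlier, Duits, Kuijlaars and Lenells \cite{CDKL} on periodically weighted tilings of a hexagon. Their polynomials are orthogonal on a closed contour with weight $f(z)z^{-2N}$, where $f(z)=(z+1)^N(z+\alpha)^N$, so they are Pad\'e denominators. For general $f$, the reversed denominator $p(x)=x^nQ(1/x)$ satisfies
\begin{equation}\label{eq:orth}
\oint p(x)\,x^j f(1/x)\,dx=0,\qquad j=0,\dots,n-1,
\end{equation}
on any large circle. Our argument shares the following feature with \cite{CDKL}. The contour is at our disposal, and one does not need strong asymptotics of the polynomials. It is enough to find a contour and a $g$-function for which the normalized solution of the Riemann--Hilbert (RH) problem of \cite{FIK} stays bounded.

In \cite{CDKL} the $g$-function comes from an explicit equilibrium measure, and existence of the polynomials from positivity. We have neither. Instead we minimize a convex functional, whose Euler--Lagrange equation balances the $g$-function against the diagonal of a Christoffel--Darboux kernel. The minimum depends on the radius of the contour and on a parameter dual to the degree. A maximum principle in these two variables selects a degree at which the normalized RH problem is close to the identity.

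Several tools are classical. The use of singular values of Hankel operators goes back to \cite{AAK}, and that of their products to \cite{Par}. The factorization in Section \ref{sec:fact} is the Iwasawa decomposition of a loop group \cite{PS}. The functional is modelled on that of Kempf and Ness \cite{KN}. The rule that selects the degree is an analogue of the central index in Wiman--Valiron theory.

\section{Statement of results}

\subsection{Preliminaries}

If $f$ is holomorphic near a circle $\mathcal C$, let $\rho_n(f,\mathcal C)$ be the infimum of $\max_{\mathcal C}|f-r|$ over rational functions $r$ of degree at most $n$.

\begin{definition}
The function $f$ is \emph{rapidly approximable on $\mathcal C$} if
\[
\rho_n(f,\mathcal C)^{1/n}=O\big((\log n)^{-\gamma}\big)\qquad\text{for some }\gamma>2.
\]
\end{definition}

If $f$ is meromorphic in $\C$ with Nevanlinna characteristic $T(R,f)$, its \emph{hyper-order} and \emph{lower hyper-order} are the upper and lower limits of $\log^+\log^+T(R,f)/\log R$ as $R\to\infty$. We write
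\[
H_0=1,\qquad H_n=\det\,[c_{i+j+1}]_{i,j=0}^{n-1}.
\]

\subsection{Main results}

\begin{theorem}\label{thm:disk}
Let $f$ be meromorphic in $|z|<1$ and holomorphic at $0$. Suppose that $f$ is rapidly approximable on $|z|=r$ for values $r<1$ arbitrarily close to $1$. Then a subsequence of $[n/n]$ converges to $f$ uniformly on every compact subset of the unit disk that contains no pole of $f$.
\end{theorem}

\begin{theorem}\label{thm:plane}
Let $f$ be meromorphic in $\C$, holomorphic at $0$, and of lower hyper-order less than $1$. Then a subsequence of $[n/n]$ converges to $f$ uniformly on every compact subset of $\C$ that contains no pole of $f$.
\end{theorem}

In the absence of poles the subsequence can be read off from the Taylor coefficients.

\begin{theorem}\label{thm:index}
Let $f$ be holomorphic at $0$ and not rational. Assume one of the following.
\begin{enumerate}
\item[\rm(a)] $f$ is entire of hyper-order less than $1$. Put $\Omega=\C$.
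\item[\rm(b)] There is a compact convex set $\Sigma\subset\C$ such that $f(1/x)$ is holomorphic outside $\Sigma$ and rapidly approximable on every circle that surrounds $\Sigma$. Put $\Omega=\{z:1/z\notin\Sigma\}$.
\end{enumerate}
Then for large $S$ the sequence $|H_n|e^{Sn^2}$ attains its maximum. If $n=n(S)$ is any maximizer, then $n(S)\to\infty$ and
\[
f-[n/n]=O(e^{-nS/2})\qquad\text{as }S\to\infty,
\]
uniformly on compact subsets of $\Omega$.
\end{theorem}

\subsection{The normalized Riemann--Hilbert problem}

All three theorems come from one proposition. Let $0<\Delta<1$ and let $w(z)=\sum_{k\ge1}c_kz^k$ be holomorphic near $|z|\le e^\Delta$. Denote by $\tau_1\ge\tau_2\ge\cdots$ the singular values of the Hankel matrix $[c_{i+j+1}e^{(i+j+1)\Delta}]_{i,j\ge0}$. For $0<\eta<1$ and $S>0$ consider the condition
\begin{equation}\label{eq:A}
\tau_1\cdots\tau_j\le e^{\Lambda j-(S+1)j^2}\quad\text{for all }j\ge1,\qquad\text{where }\Lambda=\exp(e^{\eta S}).
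\end{equation}
It implies $|H_n|e^{Sn^2}\le e^{\Lambda n-n^2}$. So a maximizer of $|H_n|e^{Sn^2}$ exists, and each one satisfies $n\le\Lambda$. We use the notation
\[
\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad \sL(G)=\begin{pmatrix}1&0\\G&1\end{pmatrix},\qquad \T=\{|x|=1\}.
\]

\begin{proposition}\label{prop:main}
Given $\eta,\Delta,\delta,r\in(0,1)$, the following holds for all sufficiently large $S$. Suppose that $w$ satisfies \eqref{eq:A} and that $n$ maximizes $|H_n|e^{Sn^2}$. Then there are a polynomial $g$ and an entire $2\times2$ matrix function $C$ with $\det C=1$ such that $\Re g(z)\ge nS/2$ for $|z|\le r$, and
\begin{equation}\label{eq:X}
X(x)=\lambda(x)^{-\sigma_3}\,\sL\big(w(1/x)\big)\,C(x),\qquad \lambda(x)=x^ne^{g(1/x)},
\end{equation}
satisfies $\|X(x)-I\|\le\delta$ for $x\in\T$.
\end{proposition}

Up to transposition, $\sL(w(1/x))$ is the jump matrix of the RH problem for \eqref{eq:orth}. The factor $\lambda^{-\sigma_3}$ is the $g$-function normalization, and $C$ only changes the unknown inside the circle.

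\subsection{Some comments on the hypotheses}

\begin{remark}[Essential singularities]
Let $f(z)=\sum_{k=1}^ph_k(1/(z-z_k))$, where $z_k\ne0$ and the $h_k$ are entire of hyper-order less than some $\eta<1/(2p)$. The $m$th Taylor coefficient of $h_k$ has $m$th root $O((\log m)^{-1/\eta})$. Truncation gives $\rho_n^{1/n}=O((\log n)^{-1/(p\eta)})$ on every circle that avoids the $z_k$. Theorem \ref{thm:index}(b) applies, with $\Sigma$ the convex hull of the points $1/z_k$.
\end{remark}

\begin{remark}[Natural boundaries and infinite order]
Theorem \ref{thm:disk} applies to $\sum_{k\ge3}a_k/(z-z_k)$ whenever $|z_k|\ge1$ and $|a_k|\le(\log k)^{-3k}$. Such a function may have the unit circle as a natural boundary. Theorems \ref{thm:plane} and \ref{thm:index}(a) apply to functions of infinite order such as $\exp(\cosh\sqrt z)$.
\end{remark}

\begin{remark}[What remains open]\label{rem:limit}
By \cite{L03,Bus}, the approximation hypothesis in Theorem \ref{thm:disk} cannot be deleted. We do not know whether $\rho_n^{1/n}\to0$ suffices there, or whether Theorem \ref{thm:plane} holds without a growth condition. The restriction enters through the upper bound on $\ell$ in Lemma \ref{lem:curve}.
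\end{remark}

\subsection{Overview of the rest of the paper}

In Section \ref{sec:sv} we verify \eqref{eq:A}. In Section \ref{sec:g} we introduce the variational problem for the $g$-function, compute its first two variations, and relate it to $H_n$. Proposition \ref{prop:main} is proved in Section \ref{sec:contour}. In Section \ref{sec:rh} we solve the RH problem, including the poles of $f$, and prove the theorems.

\section{Singular values}\label{sec:sv}

Suppose that $f$ is not rational, is meromorphic near $|z|\le e^\Delta$, and has no pole at $0$ or in $1\le|z|\le e^\Delta$. Let $z_1,\dots,z_d$ be its poles in the unit disk, repeated according to multiplicity. Put
\begin{equation}\label{eq:Ft}
F(x)=f(1/x),\qquad \Pi(x)=\prod_{j=1}^d(x-1/z_j),\qquad \widetilde F=\Pi^2F.
\end{equation}
Then $\widetilde F(x)$ is the sum of a polynomial in $x$ and a function $w(1/x)$, where $w(0)=0$ and $w$ is holomorphic near $|z|\le e^\Delta$. The function $w$ is not rational, and $w=f-f(0)$ if $d=0$.

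\begin{lemma}\label{lem:sv}
\begin{enumerate}
\item[\rm(a)] If $f$ is rapidly approximable on $|z|=e^\Delta$, then $w$ satisfies \eqref{eq:A} for some $\eta<1$ and all large $S$.
\item[\rm(b)] If $f$ is meromorphic in $\C$ of lower hyper-order less than $1$, then $w$ satisfies \eqref{eq:A} for some $\eta<1$ and arbitrarily large $S$. If the hyper-order is less than $1$, this holds for all large $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
The norm of a Hankel operator is at most the supremum of its symbol. For a rational symbol, its rank is the number of poles inside the circle (Kronecker's theorem).

(a) Applying these facts on $|x|=e^{-\Delta}$ gives $\tau_{j+1}=O(\rho_j)$. Choose $\eta\in(2/\gamma,1)$ and let $S$ be large. If $j\ge\Lambda^{1/2}$, then $\gamma\log\log j\ge\gamma\eta S-O(1)$, so $\tau_{j+1}\le e^{-2(S+1)j}$. If $j<\Lambda^{1/2}$, then $\tau_{j+1}\le\tau_1\le e^{\Lambda/2-2(S+1)j}$. Multiplying these bounds gives \eqref{eq:A}.

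(b) We have $T(R,w)\le T(R,f)+O(\log R)$. Put $T=1+T(4R,w)$. The function $w$ has $O(T)$ poles $b$ in $|z|<2R$, and for $|z|\le R$ the Poisson--Jensen formula gives
\[
\log|w(z)|\le3T+\sum_b\log\frac{4R}{\big||z|-|b|\big|}.
\]
By averaging the right-hand side over $|z|\in[R/2,R]$, we find $R'\in[R/2,R]$ with $\log|w|\le O(T)$ on $|z|=R'$. Write $w=w_0+w_1$, where $w_1$ is the sum of the principal parts in $|z|<R'$. The degree $m$ of $w_1$ is $O(T)$.

Define $S$ by $e^{S+1}=e^{-\Delta}R/2$. The Hankel matrix of $w_0$ at radius $e^\Delta$ is $\mathsf DA_0\mathsf D$, where $\|A_0\|\le e^{O(T)}$ and $\mathsf D=\diag\big((e^\Delta/R')^{j+1/2}\big)$. By Horn's inequality, the product of its first $j$ singular values is at most $e^{O(T)j-(S+1)j^2}$. Adding $w_1$ is a perturbation of rank at most $m$, and $j^2-(j-m)_+^2\le2mj$. Hence
\[
\tau_1\cdots\tau_j\le e^{O(ST)j-(S+1)j^2}.
\]
If $T\le\exp(R^{\eta'})$ with $\eta'<\eta<1$ and $R$ is large, this gives \eqref{eq:A}.
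\end{proof}

\section{Variational problem and $g$-function}\label{sec:g}

\subsection{Preliminaries}

The symbol $\int$ denotes the mean over $\T$. A prime is the derivative in $\theta$, where $x=e^{i\theta}$, and $D=x\,d/dx$. We write $P_+$ and $P_-$ for the projections of $L^2(\T)$ onto the Hardy space $H^2$ and its orthogonal complement $H^2_-$. For scalar or vector valued $\phi$ we put
\begin{equation}\label{eq:star}
\|\phi\|_*^2=\sum_k|k|\,|\widehat\phi_k|^2=\iint\frac{|\phi(x)-\phi(y)|^2}{|x-y|^2},
\end{equation}
and $|D|$ is the Fourier multiplier $|k|$. Traceless Hermitian $2\times2$ matrices are identified with vectors in $\mathbb R^3$ through the Pauli matrices. Thus $a\cdot b=\frac12\tr(ab)$ and $[a,b]=2i\,a\times b$.

In this section $w_N(z)=\sum_{k=1}^Nc_kz^k$ is a fixed polynomial. Our variables are $\mu,s\in\mathbb R$ and a polynomial $u(z)=\sum_{k=1}^Nu_kz^k$. Put
\[
u_s(x)=u(e^s/x),\qquad t(x)=\sum_{k=1}^Nt_kx^k,\quad t_k=\overline{u_k}\,e^{ks},\qquad G(x)=e^{\mu+t(x)}w_N(e^s/x).
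\]
Note that $t=\overline{u_s}$ on $\T$. Let $A=P_-G:H^2\to H^2_-$ be the Hankel operator with symbol $G$. Its matrix $[\widehat G_{-i-j-1}]_{i,j\ge0}$ is symmetric and vanishes for $i+j\ge N$.

\begin{definition}
We define
\[
\cF(\mu,s,u)=\log\det(I+A^*A)+\frac12\sum_{k=1}^Nk|t_k|^2,\qquad \cG(\mu,s)=\min_u\cF(\mu,s,u).
\]
\end{definition}

The minimum exists and is non-negative. The $g$-function will be $(\mu+u)/2$, with $u$ the minimizer.

\subsection{Factorization and Christoffel--Darboux formula}\label{sec:fact}

Let $L=\sL(P_-G)$. The matrix $L^*L$ is a positive definite trigonometric polynomial with determinant $1$. By the matrix Fej\'er--Riesz theorem \cite{Ros}, $L^*L=O^*O$ for a matrix polynomial $O$ of degree at most $N$ that is invertible in the closed unit disk. We normalize $O(0)$ to be upper triangular with positive diagonal, and then $\det O=1$. The function $O^{-1}(O(0)^*)^{-1}$ is the solution $Z$ of the positive definite Toeplitz system $P_+(L^*LZ)=I$. Therefore $O$ depends smoothly on $(\mu,s,u)$.

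The matrix $U=LO^{-1}$ takes values in $SU(2)$ on $\T$. It has the form $\sL(G)C_0$, with $C_0$ entire and $\det C_0=1$. Its first row $v=\sum_jv_jx^j$ is a polynomial of degree at most $N$. Moreover
\[
UH^2(\C^2)=\{(p,Ap):p\in H^2\}\oplus(0\oplus H^2).
\]
Comparing two expressions for the orthogonal projection onto this space, we get
\begin{equation}\label{eq:proj}
(UP_+U^*)_{11}=(I+A^*A)^{-1}P_+,\qquad (UP_+U^*)_{21}=A(I+A^*A)^{-1}P_+.
\end{equation}
Let $\Gamma=A^*A(I+A^*A)^{-1}$. Since $vv^*=1$ on $\T$, the first identity gives $\Gamma_{jl}=\sum_{i\ge1}v_{j+i}v_{l+i}^*$. In other words, $\Gamma$ has the Christoffel--Darboux kernel $(1-v(x)v(y)^*)/(1-x\bar y)$. Its diagonal is the real function $\rho=(Dv)v^*$, and summation gives
\begin{equation}\label{eq:traces}
\tr(\Gamma x^k)=\int x^k\rho\quad(k\ge0),\qquad \sum_{j\ge0}\big(j+\tfrac12\big)\Gamma_{jj}=\frac12\int|Dv|^2.
\end{equation}

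Next we set $V=e^{i(\Im t)\sigma_3}U$. This is again $SU(2)$-valued, and
\begin{equation}\label{eq:V}
V(x)=M(e^s/x)\,C(x),\qquad M(z)=e^{-(\mu+u(z))\sigma_3/2}\,\sL(w_N(z)),
\end{equation}
where $C=e^{(\mu+t)\sigma_3/2}C_0$ is entire with determinant $1$. The matrices
\[
\nu=V^{-1}\sigma_3V,\qquad \omega=V^{-1}DV
\]
are traceless and Hermitian, with $|\nu|=1$ and $\nu'=2\,\omega\times\nu$. From the first row of $V$ we find
\begin{equation}\label{eq:varrho}
\varrho:=\nu\cdot\omega=\rho+\Re Dt,\qquad |\omega|^2=|Dv|^2+2\rho\Re Dt+(\Re Dt)^2.
\end{equation}

\subsection{First and second variations}

\begin{lemma}\label{lem:var}
Move $(\mu,s,u)$ along a straight line with velocity $(a,b,\dot u)$. Put $h=a+\dot u(e^s/x)$, $\phi=\Re h$ and $\chi=\phi\nu+2b\omega$. Then
\begin{align}
\dot\cF&=2\int\big(\phi\varrho+b|\omega|^2\big),\label{eq:first}\\
\ddot\cF&=\|\chi\|_*^2+\|\phi\|_*^2+4b\int\varrho\,|D|\phi.\label{eq:second}
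\end{align}
\end{lemma}

\begin{proof}
We have $\dot G=(\bar h+2bDt)G-bDG$, and $\bar h+2bDt$ is a polynomial in $x$. The derivative of $\log\det(I+A^*A)$ is $2\Re\tr\big((I+A^*A)^{-1}A^*\dot A\big)$. By \eqref{eq:traces}, the first term of $\dot G$ contributes $2\int\rho\,(\phi+2b\Re Dt)$. The term $-bDG$ gives $\dot A_{jl}=b(j+l+1)A_{jl}$. As $A$ is symmetric, it contributes $4b\sum_j(j+\frac12)\Gamma_{jj}=2b\int|Dv|^2$. The derivative of $\frac12\sum k|t_k|^2$ is $2\int(\Re Dt)(\phi+b\Re Dt)$. Adding these and using \eqref{eq:varrho} gives \eqref{eq:first}.

Let $\xi=V^{-1}\dot V$. Differentiating \eqref{eq:V}, we obtain
\[
\xi=-\tfrac12h\nu-b\omega+Z,\qquad Z=C^{-1}(\dot C+bDC).
\]
Since $\xi$ is anti-Hermitian, $Z+Z^*=\chi$ and $\xi=\frac12(Z-Z^*)-\frac i2(\Im h)\nu$. As $Z$ is holomorphic in the disk, $D(Z-Z^*)=|D|\chi$. As $h$ is a polynomial in $1/x$, we have $(\Im h)'=-|D|\phi$. Therefore
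\[
D\xi=\tfrac12|D|\chi+\tfrac12(|D|\phi)\nu-\tfrac i2(\Im h)[\nu,\omega].
\]
With $J=(DV)V^{-1}$, formula \eqref{eq:first} reads $\dot\cF=\int\tr(\phi\sigma_3J+bJ^2)$. Also $\dot J=V(D\xi)V^{-1}$ and $\dot\phi=b|D|\phi$. Hence
\[
\ddot\cF=\int\tr(\chi\,D\xi)+2b\int\varrho\,|D|\phi.
\]
We get \eqref{eq:second} from $\tr(\chi[\nu,\omega])=0$ and $\tr(\chi\nu)=2\phi+4b\varrho$.
\end{proof}

For $a=b=0$, formula \eqref{eq:second} shows that the Hessian of $\cF$ in $u$ is positive definite. So the minimizer is unique and smooth in $(\mu,s)$, and $\cG$ is smooth. \emph{From now on $u$ is the minimizer}, and we put
\[
\kappa=\tr\Gamma\ge0,\qquad \cE=\int|\nu'|^2.
\]

\begin{proposition}\label{prop:G}
\begin{enumerate}
\item[\rm(a)] We have $\omega=\kappa\nu+\frac12\nu\times\nu'$ and $|t_k|\le2\kappa/k$.
\item[\rm(b)] We have $\partial_\mu\cG=2\kappa$ and $\partial_s\cG=2\kappa^2+\frac12\cE$.
\item[\rm(c)] There are smooth real functions $\phi_0,\phi_1$ with means $1$ and $0$ such that the Hessian of $\cG$ in the directions $(1,0)$ and $(-2\kappa,1)$ equals, respectively,
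\[
\|\phi_0\nu\|_*^2+\|\phi_0\|_*^2\qquad\text{and}\qquad\|\nu\times\nu'+\phi_1\nu\|_*^2+\|\phi_1\|_*^2.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
The function $\varrho$ is a real trigonometric polynomial of degree at most $N$. By \eqref{eq:first} and minimality it is constant, and so it equals $\int\rho=\kappa$. Together with $\nu'=2\omega\times\nu$, this gives the formula for $\omega$. It also gives $k|t_k|/2=|\widehat\rho_k|\le\tr\Gamma$, by \eqref{eq:traces}. Part (b) follows from \eqref{eq:first}.

The Hessian of $\cG$ in the direction $(a,b)$ is that of $\cF$ in the direction $(a,b,\dot u)$, where $\dot u$ is the derivative of the minimizer. The last term of \eqref{eq:second} vanishes because $\varrho$ is constant. Since $\phi$ has mean $a$, part (c) follows, with $\phi_1=\phi+2\kappa$ in the second case.
\end{proof}

\subsection{Relation with the Hankel determinants}

Here $s=0$, the determinants $H_m$ are those of $w_N$, and implied constants are absolute.

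\begin{lemma}\label{lem:H}
\begin{enumerate}
\item[\rm(a)] For every $m\ge0$ we have $\cG(\mu,0)\ge2\log|H_m|+2m\mu$.
\item[\rm(b)] Suppose that $\cE\le2\delta^2$ with $\delta$ sufficiently small. Then there is an integer $m\ge0$ such that $|\kappa-m|=O(\delta)$, the function $X_0=x^{-m\sigma_3}V$ satisfies $\|X_0'\|_2=O(\delta)$, and
\[
\cG(\mu,0)=2\log|H_m|+2m\mu+O(\delta^2).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The matrix $A$ represents the bilinear form $\frac1{2\pi i}\oint pq\,G\,dx$ on $H^2$. On the functions $x^je^{-t/2}$, $0\le j<m$, this form has matrix $e^\mu[c_{i+j+1}]$. The Gram determinant of these functions is the Toeplitz determinant $\mathcal D_m$ with symbol $e^{-\Re t}$. If the columns of $Q$ form an orthonormal basis of their span, then
\begin{equation}\label{eq:HQ}
e^{m\mu}|H_m|=\mathcal D_m\,|\det Q^TAQ|.
\end{equation}
The Borodin--Okounkov--Geronimo--Case identity \cite{BO,GC}, for this symbol, states that
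\begin{equation}\label{eq:BO}
\mathcal D_m=\exp\Big(\frac14\sum_kk|t_k|^2\Big)\det(I-\mathcal K^*\mathcal K),\qquad \mathcal K=P_-\zeta P_+,\quad \zeta=x^me^{-i\Im t}.
\end{equation}
The last determinant is at most $1$. Also $|\det Q^TAQ|$ is at most the product of the $m$ largest singular values of $A$, and hence at most $\det(I+A^*A)^{1/2}$. This proves (a).

(b) By Proposition \ref{prop:G}(a), the matrix $(DV)V^{-1}-\kappa\sigma_3$ has norm $|\nu'|/2$. Hence $e^{-i\kappa\theta\sigma_3}V(e^{i\theta})$ varies by $O(\delta)$ on $[0,2\pi]$. Comparing its values at the endpoints gives $|\kappa-m|=O(\delta)$ for an integer $m\ge0$. It follows that $\|X_0'\|_2=O(\delta)$.

Consequently $X_0P_+X_0^*-P_+$ has Hilbert--Schmidt norm $O(\delta)$. Since $U=\zeta^{\sigma_3}X_0$, the identities \eqref{eq:proj} give
\begin{equation}\label{eq:HSb}
\big\|(I+A^*A)^{-1}P_+-\zeta P_+\bar\zeta\,\big\|_{\HS}=O(\delta),\qquad \big\|A(I+A^*A)^{-1}\big\|_{\HS}=O(\delta).
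\end{equation}
Applying $P_-$ in the first estimate gives $\|\mathcal K\|_{\HS}=O(\delta)$. So the last determinant in \eqref{eq:BO} is $1+O(\delta^2)$. For $j<m$ we have $\bar\zeta x^je^{-t/2}=x^{j-m}e^{-\bar t/2}\in H^2_-$. Hence the first estimate also gives $\|(I+A^*A)^{-1}Q\|_{\HS}=O(\delta)$.

By the second estimate in \eqref{eq:HSb}, the singular values $\alpha_j$ of $A$ satisfy $\sum_j\min(\alpha_j,1/\alpha_j)^2=O(\delta^2)$. Since $\tr\Gamma=m+O(\delta)$, exactly $m$ of them exceed $1$. Take a Takagi factorization $A=W^T\diag(A_1,A_2)W$. Here $W$ is unitary, and the diagonal matrices $A_1$ and $A_2$ contain these $m$ singular values and the remaining ones. Then
\[
\det(I+A^*A)=(1+O(\delta^2))(\det A_1)^2.
\]
Write $WQ=\binom{Q_1}{Q_2}$ in the same blocks. Then $\|Q_2\|_{\HS}=O(\delta)$ and $Q_1^*Q_1=I-Q_2^*Q_2$. With $Q_3=Q_2Q_1^{-1}$ we obtain
\[
|\det Q^TAQ|=|\det Q_1|^2\det A_1\,\big|\det(I+A_1^{-1}Q_3^TA_2Q_3)\big|=(1+O(\delta^2))\det A_1.
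\]
Substituting into \eqref{eq:HQ} completes the proof.
\end{proof}

\section{Choice of the contour}\label{sec:contour}

\subsection{An inequality for curves on the sphere}

The next lemma will be applied to the two Hessians in Proposition \ref{prop:G}(c).

\begin{lemma}\label{lem:curve}
For every $\eta'\in(0,1)$ there are $\varepsilon_0,c>0$ with the following property. Let $\nu$ be a smooth map from $\T$ to the unit sphere in $\mathbb R^3$, with $\cE=\int|\nu'|^2>0$. Let $\phi_0,\phi_1$ be smooth real functions with means $1$ and $0$, and put $\chi=\nu\times\nu'+\phi_1\nu$. Suppose that
\[
\|\phi_0\nu\|_*^2+\|\phi_0\|_*^2\le\varepsilon\le\varepsilon_0,\qquad \|\chi\|_*^2+\|\phi_1\|_*^2\le\ell\,\cE,\qquad 1\le\ell\le e^{\eta'/\varepsilon}.
\]
Then $\varepsilon\ell\ge c\min(\cE,\sqrt\cE)$.
\end{lemma}

\begin{proof}
Constants in this proof depend only on $\eta'$ and on the exponents indicated. We have $\|\chi\|_2^2=\cE+\|\phi_1\|_2^2\le2\ell\cE$. The Sobolev embedding $H^{1/2}\subset L^p$ then gives
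\begin{equation}\label{eq:Lp}
\|\nu'\|_p^2\le\|\chi\|_p^2\le C_p\,\ell\cE,\qquad p<\infty.
\end{equation}
So the probability density $\varpi=|\nu'|^2/\cE$ satisfies $\|\varpi\|_p\le C_{2p}\ell$. Fix $a\in(\eta',1)$. By Jensen's inequality, and then H\"older's inequality with $p$ large,
\[
\sum_{k\ne0}\frac{|\widehat\varpi_k|^2}{|k|}=2\iint\varpi(x)\varpi(y)\log\frac1{|x-y|}\le\frac2a\log\iint\frac{\varpi(x)\varpi(y)}{|x-y|^a}\le\frac2a\log(C\ell).
\]

Let $\psi=|\phi_0|$. The difference $|\psi(x)-\psi(y)|$ is at most the smaller of the corresponding differences for $\phi_0$ and $\phi_0\nu$. The difference for $\psi\nu$ is at most the larger of the two, as one sees by comparing the signs of $\phi_0(x)$ and $\phi_0(y)$. By \eqref{eq:star} we get $\|\psi\|_*^2\le\varepsilon/2$ and $\|\psi\nu\|_*^2\le\varepsilon$. Since $\int\psi\ge1$, the Cauchy--Schwarz inequality gives
\[
\int\psi\varpi\ge1-\Big(\frac\varepsilon a\log(C\ell)\Big)^{1/2}\ge1-\Big(\frac{\eta'+\varepsilon\log C}a\Big)^{1/2}\ge c_1>0,
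\]
provided that $\varepsilon_0$ is small. As $\nu\cdot\nu'=0$, it follows that
\begin{equation}\label{eq:dual}
c_1\cE\le\int\psi|\nu'|^2=\int\nu'\cdot(\psi\nu)'\le\sqrt\varepsilon\,\|\nu'\|_*.
\end{equation}

It remains to bound $\|\nu'\|_*$. From $\nu'=\chi\times\nu$ we have
\[
|\nu'(x)-\nu'(y)|\le|\chi(x)-\chi(y)|+|\chi(x)|\,|\nu(x)-\nu(y)|.
\]
Let $\mathcal M$ be the Hardy--Littlewood maximal function of $|\nu'|$. Then $|\nu(x)-\nu(y)|\le\min(2,C\mathcal M(x)|x-y|)$. So the mean over $y$ of $|\nu(x)-\nu(y)|^2/|x-y|^2$ is at most $C\mathcal M(x)$. By \eqref{eq:Lp} and the maximal inequality,
\[
\|\nu'\|_*^2\le2\|\chi\|_*^2+C\|\chi\|_4^2\,\|\mathcal M\|_2\le C\ell\cE\,(1+\sqrt\cE).
\]
With \eqref{eq:dual} this gives $\cE\le C\varepsilon\ell\,(1+\sqrt\cE)$, which proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{prop:main}}

We may assume that $\delta$ is small, and it suffices to obtain $\|X-I\|=O(\delta)$ with an absolute constant. Recall that $n\le\Lambda$. Put $y=\mu-2n$ and consider the rectangle
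\[
\mathcal Q=\{(\mu,s):-1\le y\le12S\Lambda,\ 0\le s\le\Delta\}.
\]
We apply Section \ref{sec:g} to the Taylor polynomial $w_N$ of $w$. The degree $N$ is chosen last, and is large in terms of $S$ and $w$.

\medskip\noindent\emph{Step 1: an upper bound.}
For $s\le\Delta$, the singular values of $[c_{i+j+1}e^{(i+j+1)s}]$ are at most the $\tau_j$. By \eqref{eq:A}, their partial products are at most those of the sequence $e^{\Lambda-2(S+1)j}$, $j\ge0$. The function $\log(1+e^{2\mu+2\xi})$ is increasing and convex in $\xi$, so Weyl's majorization inequality applies. The Hankel matrices of $w_N$ converge to those of $w$ in Hilbert--Schmidt norm, uniformly in $s\in[0,\Delta]$. Taking $u=0$, we get on $\mathcal Q$, for large $N$,
\begin{align*}
\cG&\le1+\sum_{j\ge0}\log\big(1+e^{2(\mu+\Lambda-2(S+1)j)}\big)\\
&\le\frac{(\mu+\Lambda)^2}{2(S+1)}+2(\mu+\Lambda)+4\le\frac{(y+4\Lambda)^2}{2S}.
\end{align*}
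Define
\[
\Psi(\mu,s)=\frac{y^2}{2(S-1-s)}.
\]
Since $\Psi\ge y^2/(2(S-1))$, we have
\begin{equation}\label{eq:upper}
\cG-\Psi\le8\Lambda^2\ \text{ on }\mathcal Q,\qquad \cG-\Psi<0\ \text{ for }y=12S\Lambda.
\end{equation}

\medskip\noindent\emph{Step 2: a barrier.}
Fix $\eta'\in(\eta,1)$, and put $\varepsilon=1/(S-2)$ and $\beta=8/(\Delta\delta)$. Let $Y$ solve
\[
\frac{dY}{ds}=\ell(Y)\,Y,\qquad Y(0)=\delta^2,\qquad \ell(Y)=\min\big(e^{\eta'/\varepsilon},\beta\sqrt Y\big),
\]
and let $B(s)=\int_0^sY$. Then $B$ is of class $C^2$, and $\ell(Y)\ge1$. The time that $Y$ needs to reach $20\Lambda^2/\Delta$ is at most
\[
\frac2{\beta\delta}+e^{-\eta'(S-2)}\log\frac{20\Lambda^2}{\Delta\delta^2}.
\]
Since $\log\Lambda=e^{\eta S}$, this is less than $\Delta/2$ for large $S$. Hence $B(\Delta)\ge10\Lambda^2$.

\medskip\noindent\emph{Step 3: the maximum principle.}
Let $(\mu,s)$ maximize $\cG-\Psi-B$ on $\mathcal Q$. The maximum is non-negative, as we see at $y=s=0$. By \eqref{eq:upper} it is not attained at $s=\Delta$ or at $y=12S\Lambda$. It is not attained at $y=-1$ either, because $\partial_\mu(\cG-\Psi)>0$ there. Proposition \ref{prop:G}(b) therefore gives
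\begin{equation}\label{eq:crit}
y=2\kappa(S-1-s),\qquad \partial_s\Psi=2\kappa^2,\qquad \cE\le2Y(s),
\end{equation}
with equality in the last relation if $s>0$. In particular $\kappa\le12\Lambda$.

Suppose that $s>0$. Then the Hessian of $\cG-\Psi-B$ is negative semi-definite. We have $\partial_\mu^2\Psi\le\varepsilon$. By \eqref{eq:crit}, $\Psi$ is linear along the line through our point with direction $(-2\kappa,1)$. So the two expressions in Proposition \ref{prop:G}(c) are at most $\varepsilon$ and $\ell(Y)Y\le\ell(Y)\cE$, respectively. Lemma \ref{lem:curve} gives
\[
c\min(\cE,\sqrt\cE)\le\varepsilon\,\ell(Y)\le\varepsilon\beta\sqrt\cE.
\]
As $\cE\ge2\delta^2$, this is impossible for large $S$. We conclude that $s=0$ and $\cE\le2\delta^2$.

\medskip\noindent\emph{Step 4: identification of the degree.}
Let $m$ be the integer from Lemma \ref{lem:H}(b). For large $N$, the determinants $H_m$ and $H_n$ of $w_N$ agree with those of $w$. We have $\Psi(\mu,0)\ge2my-2(S-1)m^2$. So the maximum of $\cG-\Psi-B$ is at most
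\[
2\big(\log|H_m|+Sm^2\big)+2n^2-2(m-n)^2+O(\delta^2).
\]
On the other hand, Lemma \ref{lem:H}(a) at the point $s=0$, $y=2(S-1)n$ of $\mathcal Q$ shows that the maximum is at least $2(\log|H_n|+Sn^2)+2n^2$. By the choice of $n$ we get $(m-n)^2=O(\delta^2)$. Thus $m=n$.

\medskip\noindent\emph{Step 5: conclusion.}
Put $g=(\mu+u)/2$. By \eqref{eq:crit} and Proposition \ref{prop:G}(a),
\[
\Re g(z)\ge n+\kappa\big(S-1+\log(1-|z|)\big),\qquad|z|<1.
\]
Since $\kappa\ge3n/4$, this is at least $nS/2$ for $|z|\le r$ and large $S$. By Lemma \ref{lem:H}(b), the matrix $X_0(x)X_0(1)^{-1}$ is $I+O(\delta)$ on $\T$. By \eqref{eq:V} it has the form \eqref{eq:X}, with $w_N$ in place of $w$.

Replacing $w_N$ by $w$ multiplies this matrix on the left by $\sL\big(\lambda^2\,(w-w_N)(1/x)\big)$. On $\T$ we have $|\lambda^2|\le e^{\mu+2\kappa(1+\log N)}$ and $w-w_N=O(e^{-N\Delta})$. The bounds on $\mu$ and $\kappa$ do not depend on $N$. So this factor tends to $I$ as $N\to\infty$, and the proof is complete. \qed

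\section{Riemann--Hilbert problem and proofs of the theorems}\label{sec:rh}

\subsection{Solution of the normalized problem}

Let $f$, $d$, $F$, $\Pi$, $\widetilde F$ and $w$ be as in Section \ref{sec:sv}.

\begin{proposition}\label{prop:rh}
Let $K$ be a compact subset of the unit disk that contains no pole of $f$. Fix $\eta<1$, and let $S\to\infty$ through values for which $w$ satisfies \eqref{eq:A}. Let $n$ maximize $|H_n|e^{Sn^2}$, where the $H_n$ are the determinants of $w$. Then $n\to\infty$, and
\[
f-[n+d/n+d]=O(e^{-nS})\qquad\text{uniformly on }K.
\]
\end{proposition}

\begin{proof}
Since $w$ is not rational, Kronecker's theorem gives $H_m\ne0$ for infinitely many $m$. This forces $n\to\infty$.

Let $K'=\{x:1/x\in K\}$. Surround the points $x_j=1/z_j$ by small disjoint closed disks in $|x|>1$, one for each distinct point. We take them disjoint from $K'$, and such that they contain no other zeros of $\widetilde F$. Let $\gamma$ be the union of their positively oriented boundaries. Choose $r<1$ such that $K'$ and these disks lie in $|x|\ge1/r$.

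We apply Proposition \ref{prop:main}, with $\delta$ small in terms of $r$. The polynomial part of $\widetilde F$ can be absorbed into $C$, so that
\[
X=\lambda^{-\sigma_3}\sL(\widetilde F)\,C.
\]
For $|x|\ge1/r$ we have $|\lambda(x)|^{-2}\le e^{-nS}$.

For $\varphi\in H^2_-$, viewed as a function on $|x|>1$, let $\mathcal R\varphi$ be the sum of the principal parts of $\varphi/(\lambda^2\widetilde F)$ at the points $x_j$. Outside the small disks,
\[
\mathcal R\varphi(x)=\frac1{2\pi i}\oint_\gamma\frac{\varphi(\xi)}{\lambda(\xi)^2\widetilde F(\xi)}\,\frac{d\xi}{x-\xi}.
\]
Thus $\mathcal R\varphi\in H^2$, and $\mathcal R\varphi=O(e^{-nS}\|\varphi\|_2)$ on $\T\cup K'$. We look for $\varphi=(\varphi_1,\varphi_2)^T\in H^2_-(\C^2)$ such that
\[
\varphi=P_-\big((I-X^{-1})\Phi\big),\qquad\text{where}\quad\Phi=\begin{pmatrix}\Phi_1\\\Phi_2\end{pmatrix}=\begin{pmatrix}1+\varphi_1+\mathcal R\varphi_2\\\varphi_2\end{pmatrix}.
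\]
The right-hand side is a contraction in $\varphi$, so there is a solution with $\|\varphi\|_2=O(\delta)$. Since $P_-\Phi=\varphi$, the equation says that $X^{-1}\Phi\in H^2(\C^2)$. Hence $\lambda\Phi_1$ and $\widetilde F\lambda\Phi_1-\lambda^{-1}\Phi_2$ belong to $H^2$. The polynomial $\Pi$ has no zeros in the closed unit disk. Therefore
\[
p=\Pi\lambda\Phi_1,\qquad q=Fp-\frac{\Phi_2}{\Pi\lambda}=F\Pi\lambda\Big(\Phi_1-\frac{\Phi_2}{\lambda^2\widetilde F}\Big)
\]
also belong to $H^2$.

These formulas continue $p$ and $q$ to $|x|>1$, with possible poles only at the $x_j$. At $x_j$ the functions $\widetilde F$ and $\Pi$ vanish to the same order, so $p$ is regular there. The function $q$ is regular there by its second expression and the definition of $\mathcal R$. At infinity, $\Phi_1\to1$ and $\Phi_2=O(1/x)$. So $p$ and $q$ are polynomials with $\deg p=n+d$ and $\deg q\le n+d$, and
\[
F-\frac qp=\frac{\Phi_2}{\Pi^2\lambda^2\Phi_1}=O\big(x^{-2(n+d)-1}\big)\qquad\text{as }x\to\infty.
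\]
This identifies $q(1/z)/p(1/z)$ as $[n+d/n+d]$. On $K'$ we have $|\varphi(x)|\le\|\varphi\|_2/\sqrt{1-r^2}$. Hence $|\Phi_1|\ge\frac12$ and $|\Phi_2|\le1$ there, for small $\delta$ and large $S$. Since $|\Pi|$ is bounded below on $K'$, the estimate follows.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:disk} and \ref{thm:plane}}

If $f$ is rational, then $[n/n]=f$ for large $n$. Otherwise, let $K$ be a compact set as in the statement. Choose radii $r_1<r_2<e\,r_1$ such that $K\subset\{|z|<r_1\}$ and $f$ has no poles in $r_1\le|z|\le r_2$. For Theorem \ref{thm:disk} we also take $r_2<1$ such that $f$ is rapidly approximable on $|z|=r_2$.

Pad\'e approximation commutes with dilations, and the lower hyper-order is invariant under them. So we may rescale to $r_1=1$ and $r_2=e^\Delta$. Lemma \ref{lem:sv} and Proposition \ref{prop:rh} then give approximants of arbitrarily large index with arbitrarily small error on $K$. Applying this to an exhaustion by compact sets yields the subsequence. \qed

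\subsection{Proof of Theorem \ref{thm:index}}

Let $F(x)=f(1/x)$, and put $\Sigma=\{0\}$ in case (a). Since $\Sigma$ is convex, every point outside $\Sigma$ lies outside some closed disk $|x-x_0|\le\alpha$ that contains $\Sigma$ in its interior. In case (a) we take $x_0=0$. By compactness, it suffices to prove the estimate on compact subsets of the exterior of one such disk, with $x=\infty$ included.

Replace $F(x)$ by $F(x_0+\alpha x)$. This change of variable commutes with diagonal Pad\'e approximation at infinity, and it multiplies $H_n$ by $\alpha^{-n^2}$. So the maximizers for the new function with parameter $S+\log\alpha$ are exactly the maximizers for $f$ with parameter $S$. The new function is in the setting of Section \ref{sec:sv}, with $d=0$ and $\Delta$ small. By Lemma \ref{lem:sv} it satisfies \eqref{eq:A} for all large values of the parameter. In particular the maximum is attained. Proposition \ref{prop:rh} gives $n\to\infty$ and an error $O(e^{-n(S+\log\alpha)})=O(e^{-nS/2})$. \qed

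\end{document}
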